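\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\oN}{{\mathbb N}}
\newcommand{\oR}{{\mathbb R}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\fp}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

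\begin{document}

\title[Geometry of hyperbolic monopoles of arbitrary mass]{Pluricomplex and Riemannian geometry of hyperbolic monopoles of arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the moduli space of hyperbolic monopoles, described by spectral curves, is pluricomplex at every point, for every charge and every positive mass. Its natural twistor metric is real, positive-definite and complete.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the geometry of the moduli space $\sM_{k,m}$ of framed $SU(2)$-monopoles of charge $k$ and mass $m$ on hyperbolic $3$-space. A point of $\sM_{k,m}$ is a spectral curve $S\subset\oP^1\times\oP^1$ together with a trivialisation of a certain line bundle on $S$. The graph of the trivialisation is a curve in a complex $3$-fold, and we write $N$ for its normal bundle. Our main result (Theorem \ref{main}) is that
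\begin{equation} H^\ast(S,N(-2,0))=H^\ast(S,N(-1,-1))=H^\ast(S,N(0,-2))=0\label{vanish}\end{equation}
{\em at every point of $\sM_{k,m}$, for every $k\geq1$ and every real $m>0$}. The whole of $\sM_{k,m}$ is therefore a strongly integrable pluricomplex manifold in the sense of Bielawski and Schwachh\"ofer \cite{BS}. In particular, it has a $2$-sphere of complex structures $J_\zeta$ which split the complexified tangent space as $\cx^{2k}\otimes\cx^2$. The statement fails for $m=0$, and it fails for every other integer twist of $N$ (Remark \ref{sharp}).
\par
The splitting leads to a natural complex bilinear form $g$ on $T\sM_{k,m}$. We show (Theorems \ref{metric} and \ref{complete}) that {\em $g$ is a complete Riemannian metric}, Hermitian for every $J_\zeta$ and invariant under $PSL(2,\cx)$. We also show (Theorem \ref{rat}) that, for every $m>0$, each of the complex structures identifies $\sM_{k,m}$ with the space of based rational maps of degree $k$.
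\par
The vanishing and the positivity of $g$ come from one inequality. If $v$ is a nonzero section of $N(0,-1)$, then $\bar v\wedge v$ is a polynomial of bidegree $(k-1,k-1)$, and we prove that its leading coefficient is positive. To do this, we describe monopoles by an ordinary differential equation for two $k\times k$ matrices on the interval $[0,2m]$. The leading coefficient then becomes a sum of squares, in the form of an integral over this interval together with two further nonnegative terms.
\par
The description of $\sM_{k,m}$ as a space of curves in a $3$-fold is due to Nash \cite{Nash}, who proved the vanishing for $N(-1,-1)$ and constructed the symplectic form from which $g$ is built. Bielawski and Schwachh\"ofer \cite[Theorem 8.3]{BS} proved \eqref{vanish} on an open dense subset of $\sM_{k,m}$, assuming $2m\in\oN$. They expected it to hold everywhere, and they asked whether the resulting metric is positive-definite \cite[Remarks 8.5 and 8.6]{BS}. In \cite{BS2} they obtained \eqref{vanish} near the Euclidean limit. There is also a gauge-theoretic approach, which begins with the work of Figueroa-O'Farrill and Gharamti \cite{FG} on supersymmetry. For $2m\in\oN$, Franchetti and Harland \cite{FH1} have constructed in this way an almost pluricomplex structure, whose integrability they leave open, and a complex-valued $L^2$-form. Their computation in \cite{FH2}, combined with our results, shows that this form is different from $g$ (Remark \ref{L2}).
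\par
Our differential equation is obtained from a linear flow on the Jacobian, as Nahm's equations are in Hitchin's paper \cite{Hit}. At integer times the line bundles are those used by Murray and Singer \cite{MS2} to integrate the discrete Nahm equations of Braam and Austin \cite{BA}. The solution exists on the whole interval because of the vanishing theorem of Murray, Norbury and Singer \cite{MNS}. Our monotonicity and comparison arguments play the part of Donaldson's convexity in \cite{Don}.

\bigskip

{\em Remark on terminology.} Curves may be singular or nonreduced. The space $\sM_{k,m}$ is defined by conditions on spectral curves (Definition \ref{spectral}), as in \cite{NR}. For $2m\in\oN$ it is the usual moduli space (Theorem \ref{rat}). For other masses it contains every monopole satisfying the boundary conditions of \cite{MS1}; we do not prove the converse. Numbered references to \cite{BS} are to its arXiv version of April 2011.

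\section{Acyclic sheaves on $\oP^1\times\oP^1$ and a flow of matrices\label{sheaves}}

On $Q=\oP^1\times\oP^1$ we use coordinates $(z,w)$, related to those of \cite{BS} by $z=\zeta$, $w=-1/\eta$. The real structure is then $\sigma(z,w)=(\bar w,\bar z)$, with fixed set $\ol\Delta=\{w=\bar z\}$. We put $Q^\circ=Q-\ol\Delta$ and write $\pi_1,\pi_2$ for the projections. The lines $D_1=\{z=\infty\}$ and $D_2=\{w=\infty\}$ meet at a point of $\ol\Delta$. We identify $\sO(i,j)$ with $\sO(iD_1+jD_2)$, so that sections of $\sG(i,j)$ are meromorphic sections of $\sG$.
\par
We need a concrete model for the powers of $\sO(1,-1)$ on $Q^\circ$ (cf. \cite{MS1}). Let
$$\lambda=\frac{\bar z-w}{1+|z|^2},\qquad e_1=z\lambda,\qquad e_2=-\lambda/w.$$
The function $e_i$ is smooth near $D_i\cap Q^\circ$, with $e_1=1$ on $D_1$ and $e_2=(1+|z|^2)^{-1}$ on $D_2$. Hence
$$\theta=\bar\partial\log\lambda=\Bigl(\frac1{\bar z-w}-\frac z{1+|z|^2}\Bigr)d\bar z$$
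is smooth on $Q^\circ$. Let $L^t$ be the trivial line bundle with the holomorphic structure $\bar\partial-t\theta$. It has the holomorphic frame $e_i^t$ near $D_i$, and the meromorphic section $\lambda$ identifies $L^1$ with $\sO(1,-1)$. These bundles are homogeneous for the action of $SL(2,\cx)$ on $Q^\circ$ by a M\"obius map in $z$ and its conjugate in $w$.
\par
Let $\iota(z,w)=(w,z)$ and $\kappa=|\bar z-w|^2(1+|z|^2)^{-1}(1+|w|^2)^{-1}$. Then $\iota^\ast e_1=\ol{\sigma^\ast e_1}=\kappa/e_2$. For real $t$, the two maps
\begin{equation} f\mapsto\kappa^{-t}\iota^\ast f,\qquad f\mapsto f^\sigma=\kappa^{-t}\,\ol{\sigma^\ast f}\label{symm}\end{equation}
therefore take holomorphic sections of $L^t$ to holomorphic sections of $L^{-t}$, and they take $e_1^t,e_2^t$ to $e_2^{-t},e_1^{-t}$.

\begin{definition} A coherent sheaf $\sG$ on $Q$ is {\em admissible} if its support lies in $Q^\circ$ and $H^\ast(\sG)=0$. A quadruple $(B,C,p,u)$ of $n\times n$ matrices is {\em admissible} if
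$$M(z,w)=\begin{pmatrix}u&z-C\\ w-B&-p\end{pmatrix}$$
is invertible whenever $w=\bar z\in\cx$.\end{definition}

An admissible sheaf has no $0$-dimensional subsheaves, and its support contains no fibre of $\pi_1$ or $\pi_2$. The spaces $V_i=H^0(\sG|_{D_i})$ have the same dimension $n$, since $\sO(1,-1)$ is topologically trivial on $Q^\circ$. As $H^\ast(\sG)=0$, there are isomorphisms
$$\psi:V_1\to H^0(\sG(1,0)),\qquad\chi:V_2\to H^0(\sG(0,1)),$$
determined by $(z^{-1}\psi x)|_{D_1}=x$ and $(w^{-1}\chi y)|_{D_2}=y$. Let $B$ be multiplication by $w$ on $V_1$, let $C$ be multiplication by $z$ on $V_2$, and define
$$py=(\chi y)|_{D_1},\qquad ux=-(\psi x)|_{D_2}.$$
The following resolution is a form of the one in \cite{BS3}.

\begin{lemma} The sequence
$$0\to V_1\otimes\sO(0,-1)\oplus V_2\otimes\sO(-1,0)\stackrel{M}{\longrightarrow}(V_2\oplus V_1)\otimes\sO\stackrel{(\chi,\psi)}{\longrightarrow}\sG(1,1)\to0$$
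is exact. It gives a 1-1 correspondence between admissible quadruples and isomorphism classes of admissible sheaves equipped with bases of $V_1$ and $V_2$.\label{resolution}\end{lemma}
\begin{proof} Comparing polar parts along $D_1$ and $D_2$ gives
\begin{equation}\psi(w-B)+\chi u=0,\qquad\chi(z-C)-\psi p=0,\label{rel}\end{equation}
so we have a complex. The bundle $\pi_{1\ast}\sG$ has no cohomology, and hence $\psi$ is a global frame of $\pi_{1\ast}\sG(1,0)$. Thus $\psi$ generates $\sG(1,1)$ away from $D_1$. Likewise $\chi$ generates it away from $D_2$, so $(\chi,\psi)$ is surjective. Since $\det M\not\equiv0$, the cokernel of $M$ has the same Hilbert polynomial as $\sG(1,1)$, and exactness follows. Conversely, an admissible quadruple defines an admissible sheaf by this sequence, and restricting \eqref{rel} to $D_1$ and $D_2$ recovers the quadruple.\end{proof}

The Fitting ideal of $\sG$ is generated by $P=(-1)^n\det M$, and
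\begin{equation}P(z,w)=\det(w-B)\det(z-C)\det\bigl(1+(w-B)^{-1}p(z-C)^{-1}u\bigr).\label{det}\end{equation}
In particular $P$ determines $\tr(pu)$. We write
$$M(z,\bar z)^{-1}=\begin{pmatrix}G&K\\ K'&-H\end{pmatrix}.$$
Up to terms of order $|z|^{-3}$, we have $G=p/|z|^2$, $H=u/|z|^2$, $K=1/\bar z+B/\bar z^2$ and $K'=1/z+C/z^2$. For functions $f$ of this kind we define the {\em finite part} $\fp f$ of the integral over $\cx$ by
$$\frac1\pi\int_{|z|<R}f\,d^2z=\fp f+\text{const}\cdot\log R+o(1).$$
It preserves inequalities between functions whose difference is integrable.
\par
Now let $\sG_t=\sG\otimes L^t$, and use $e_i^t$ to identify $\sG_t|_{D_i}$ with $\sG|_{D_i}$. On the largest interval around $0$ on which $\sG_t$ is admissible, we obtain $\psi_t,\chi_t,p(t),u(t)$, while $B$, $C$ and $P$ are constant.

\begin{proposition} The pair $(p(t),u(t))$ is a maximal solution, among admissible quadruples, of
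\begin{equation}\dot p=\fp G,\qquad\dot u=-\fp H.\label{flow}\end{equation}
Moreover, as frames of the direct image under $\pi_2$ near $w=\infty$,
\begin{equation}e_2^{-t}\chi_t=\chi_0\bigl(1+\Gamma_t/w+O(w^{-2})\bigr),\qquad\Gamma_t=-\int_0^t\fp{K'}dt.\label{jet}\end{equation}\label{ODE}\end{proposition}
\begin{proof} By base change, all these objects depend holomorphically on $t$ and on the initial quadruple. It is enough to compute derivatives at $t=0$.
\par
By \eqref{rel}, multiplication by $w$ on $\pi_{1\ast}\sG(1,0)$ has the matrix $W(z)=B-p(z-C)^{-1}u$ in the frame $\psi$. Multiplication by $(\bar z-w)^{-1}$ therefore has the matrix $(\bar z-W)^{-1}=K$. The form $\theta$ is a multiple of $d\bar z$ and is holomorphic in $w$. Hence $\pi_{1\ast}\sG_t(1,0)$ is the same smooth bundle, with its $\bar\partial$-operator changed by multiplication by $-t\theta$. Thus $\psi_t=\psi\Phi_t$, where $\Phi_t$ is a smooth matrix function on $\oP^1$ with
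$$\partial_{\bar z}\Phi_t=t\Bigl(K-\frac z{1+|z|^2}\Bigr)\Phi_t,\qquad\Phi_t(\infty)=1.$$
The function $\gamma=\dot\Phi_0+\log(1+|z|^2)$ satisfies $\partial_{\bar z}\gamma=K$, and $\gamma=\log|z|^2+o(1)$ at infinity. The Cauchy--Pompeiu formula gives $\gamma(c)=\fp{(c-z)^{-1}K}$ for $c\in\cx$.
\par
Suppose that $C$ is diagonal with distinct entries $c_i$. Since $e_2=(1+|z|^2)^{-1}$ on $D_2$, the $i$-th row of $u(t)$ is that of $(1+|c_i|^2)^t\,u\,\Phi_t(c_i)$. The $i$-th row of $\dot u$ is then that of $u\gamma(c_i)$. As $uK=(z-C)H$, we get $\dot u=-\fp H$. By continuity this holds for all admissible quadruples.
\par
Near $z=\infty$ we have $e_1^{-t}\psi_t=\psi\Psi_t$, with $\Psi_t$ holomorphic, $\Psi_t(\infty)=1$ and
$$\dot\Psi_0=\gamma-\log|z|^2-\log(1-W/\bar z).$$
The coefficient of $1/z$ in $\dot\Psi_0$ is $\frac1{2\pi i}\oint_{|z|=R}\dot\Psi_0\,dz$. As $R\to\infty$ the last two terms contribute nothing, so by Stokes' theorem this coefficient is $\fp K$.
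\par
Now apply these two results to $\iota^\ast\sG$, using \eqref{symm}. This replaces $t,\psi,u$ by $-t,\chi,-p$, and $H(z),K(z)$ by $-G(\bar z),K'(\bar z)$. We obtain the equation for $p$ and \eqref{jet}.
\par
Finally, let $\sF_t$ be the sheaves corresponding to any solution of \eqref{flow}. By what we have proved and by uniqueness of solutions, $\sF_{t+s}\simeq\sF_t\otimes L^s$ for small $s$. Hence $\sF_t\simeq\sF_0\otimes L^t$ on the whole interval, and maximality follows.\end{proof}

\begin{example} For $n=1$ and $C=\bar B$, put $\mu=pu>0$. Then $G=p/(|z-C|^2+\mu)$ and $\fp G=-p\log\mu$. Thus $p(t)=\mu^{-t}p(0)$ and $u(t)=\mu^tu(0)$.\end{example}

\section{Hermitian solutions\label{hermitian}}

From now on the matrices have size $k$. A solution of \eqref{flow} is {\em Hermitian} if $C=B^\ast$, $p=p^\ast$ and $u=u^\ast$. The flow preserves these conditions. For such a solution $G$ and $H$ are Hermitian, $K'=K^\ast$, and $P=P(z,\bar z)>0$. With $\beta=\bar z-B$, the definition of the inverse matrix gives
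\begin{equation}\begin{gathered}Gu+K\beta=1,\qquad pK^\ast=\beta G,\qquad uK=\beta^\ast H,\\ p-pHp=\beta G\beta^\ast,\qquad u-uGu=\beta^\ast H\beta.\end{gathered}\label{ids}\end{equation}
Hermitian solutions are preserved by $(p,u)\mapsto(cp,u/c)$ for $c\in\oR^\ast$, by the reflection $(B,p,u,t)\mapsto(B^\ast,u,p,-t)$, and by the changes of basis
\begin{equation}(B,p,u)\mapsto\bigl(UBU^{-1},\,UpU^\ast,\,(U^\ast)^{-1}uU^{-1}\bigr).\label{gauge}\end{equation}

\begin{lemma} Let $(p,u)$ be a Hermitian solution on $[0,T]$ with $p(0)=aa^\ast$ for a vector $a$. Then $a$ is cyclic for $B$, $\dot p(0)$ is positive-definite on $a^\perp$, and $p>0$, $G>0$ for $t>0$. If in addition $u(T)=\pm bb^\ast$, then the sign is $+$, $b$ is cyclic for $B^\ast$, and $u>0$, $H>0$ for $t<T$.\label{pos}\end{lemma}
\begin{proof} If $a$ were not cyclic, $B^\ast$ would have an eigenvector $y\perp a$. Then $M(z,\bar z)$ would annihilate $(0,y)$ when $z$ is the eigenvalue.
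\par
At $t=0$ put $\alpha=\beta^{-1}a$. Then $G=\alpha\alpha^\ast/(1+\alpha^\ast u\alpha)$, and the denominator is $P/|\det\beta|^2>0$ by \eqref{det}. For $0\neq x\perp a$, the function $x^\ast Gx$ is integrable and nonnegative, and it is not identically zero since $a$ is cyclic. Hence $x^\ast\dot p(0)x>0$, and $p>0$ for small $t>0$.
\par
As long as $p>0$, the matrix $G^{-1}=u+\beta^\ast p^{-1}\beta$ is invertible for all $z$ and positive for large $z$. So $G>0$. Since $\det(p^{-1}G)=1/P$, the inequality of arithmetic and geometric means gives
$$\frac d{dt}\log\det p=\fp{\tr p^{-1}G}\geq k\bigl\langle P^{-1/k}\bigr\rangle.$$
The right-hand side is constant, so $p$ remains positive.
\par
If $u(T)=\pm bb^\ast$, the symmetries show that $b$ is cyclic and that $\pm u>0$, $\pm H>0$ for $t<T$. For $0<t<T$, choose $z$ and $x\neq0$ with $\beta x=0$. Then $x^\ast ux=x^\ast G^{-1}x>0$, which fixes the sign.\end{proof}

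We come to the identity on which the paper rests. Consider a solution of the linearisation of \eqref{flow}, not necessarily Hermitian, with
\begin{equation}\delta B=\Lambda,\qquad\delta C=0,\qquad\delta p=X(t),\qquad\delta u=Y(t).\label{var}\end{equation}
For $0<t<T$, Lemma \ref{pos} provides two inner products on matrices, both depending on $z$ and $t$:
$$(U,U')_G=\tr(U^\ast GU'G),\qquad(U,U')_H=\tr(U^\ast HU'G).$$

\begin{proposition} Let $(p,u)$ be a Hermitian solution on $[0,T]$ with $p(0)=aa^\ast$ and $u(T)=bb^\ast$. Suppose that \eqref{var} satisfies $X(0)=0$ and $Y(T)=b\ell$ for a row vector $\ell$. Put $A=Xp^{-1}$, $\hat\ell=\ell p(T)+b^\ast X(T)$ and
$$I(t)=\frac1\pi\int_\cx\Bigl(|Y+uA|_G^2+\bigl|\Lambda+[B,A]\bigr|_H^2\Bigr)d^2z.$$
Then
\begin{equation}\tr(\Lambda^\ast\,\delta\Gamma_T)+\hat\ell\,\ell^\ast=\int_0^TI(t)\,dt+\hat\ell\,p(T)^{-1}\hat\ell^\ast.\label{energy}\end{equation}
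If $I\equiv0$, then $\delta\det(w-B)=0$. If $I\equiv0$ and $\Lambda=0$, then $X=Y=0$.\label{squares}\end{proposition}
\begin{proof} Differentiating $M^{-1}$ gives
\begin{gather*}\delta G=-GYG+K\Lambda G+KXK^\ast,\qquad\delta H=K^\ast YK+H\Lambda K-HXH,\\ -\delta K'=K^\ast YG+H\Lambda G+HXK^\ast.\end{gather*}
Let $F=\tr(X^\ast Y)+\tr(X^\ast uXp^{-1})$. Since $\dot X=\fp{\delta G}$ and $\dot Y=-\fp{\delta H}$, the two terms of $F$ have derivatives $\fp{f_1}$ and $\fp{f_2}$, where
\begin{align*}f_1&=-|Y|_G^2+\tr\bigl(\Lambda^\ast K^\ast YG-X^\ast H\Lambda K+X^\ast HXH\bigr),\\ f_2&=2\re\tr(A^\ast u\,\delta G)-\tr(X^\ast HXp^{-1})-\tr(A^\ast uAG).\end{align*}
By \eqref{ids}, $XK^\ast=A\beta G$ and $\tr\bigl(X^\ast HX(p^{-1}-H)\bigr)=|A\beta|_H^2$. Therefore
$$-\tr(\Lambda^\ast\delta K')-f_1+\tr(X^\ast HXp^{-1})=|Y|_G^2+|\Lambda+A\beta|_H^2.$$
Also $\delta G=-GYG+K(\Lambda+A\beta)G$, and \eqref{ids} gives
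\begin{gather*}\tr(A^\ast u\,\delta G)=-(uA,Y)_G+(\beta A,\Lambda+A\beta)_H,\\ \tr(A^\ast uAG)=|uA|_G^2+|\beta A|_H^2.\end{gather*}
Adding these, and using $A\beta-\beta A=[B,A]$, we find
$$-\tr(\Lambda^\ast\delta K')-f_1-f_2=|Y+uA|_G^2+\bigl|\Lambda+[B,A]\bigr|_H^2.$$
The right-hand side is $O(|z|^{-4})$, so taking finite parts gives $\tr(\Lambda^\ast\delta\dot\Gamma_t)-\dot F=I$.
\par
As $t\to0$ we have $X=O(t)$, and $p^{-1}=O(1/t)$ by Lemma \ref{pos}. Hence $F\to0$. At $t=T$,
$$F=\ell X^\ast b+b^\ast Xp^{-1}X^\ast b=\hat\ell\,p^{-1}\hat\ell^\ast-\hat\ell\,\ell^\ast.$$
Integration over $[0,T]$ proves \eqref{energy}.
\par
If $I\equiv0$, then $Y=-uA$ and $\Lambda=[A,B]$, so that $\delta\det(w-B)=0$. Moreover $\delta G=(Gu+K\beta)AG=AG$. Hence $\dot X=A\dot p$ and $A$ is constant. From $X(0)=0$ we get $Aa=0$. If $\Lambda=0$, then $A$ commutes with $B$ and annihilates a cyclic vector, so $A=0$.\end{proof}

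The next estimate will be needed for completeness.

\begin{lemma} A Hermitian solution on a bounded interval $[t_0,t_1)$, with $p>0$ and $u\geq0$, extends beyond $t_1$.\label{extend}\end{lemma}
\begin{proof} The function $n(t)=\tr(p^{-1}BpB^\ast)$ is invariant under \eqref{gauge}. At any given time we may therefore assume $p=1$. Then $G=(u+\beta^\ast\beta)^{-1}$ and
$$\dot n=\fp{\tr(G\beta^\ast\beta)-\tr(G\beta\beta^\ast)}.$$
Both $G\beta^\ast\beta$ and $G\beta\beta^\ast$ have determinant $x=|\det\beta|^2/P$. The eigenvalues of the first lie in $[0,1]$, so its trace is at most $k-1+x$. The eigenvalues of the second are nonnegative, so its trace is at least $kx^{1/k}$. By \eqref{det}, $1-x=O(|z|^{-2})$, and so $k-1+x-kx^{1/k}=O(|z|^{-4})$. This function does not depend on $t$. Hence $\dot n$, and with it $n$, is bounded above.
\par
In the bases in which $p(t)=1$, the matrix $B$ is thus bounded. So is $u\geq0$, since $\tr(pu)$ is constant. As $P$ is fixed, these quadruples lie in a compact set of admissible ones, on which \eqref{flow} has a uniform time of existence.\end{proof}

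\section{Hyperbolic monopoles and a boundary value problem\label{bvp}}

Fix $k\geq1$ and a real number $m>0$, and put $T=2m$.

\begin{definition} A {\em spectral curve} of charge $k$ and mass $m$ is a $\sigma$-invariant curve $S\in|\sO(k,k)|$, contained in $Q^\circ$, such that
\begin{itemize}\item[(i)] $L^{T+k}|_S$ is trivial;
\item[(ii)] $H^0(S,L^t(k-1,-1))=0$ for $0\leq t\leq T$.\end{itemize}
The space $\sM_{k,m}$ consists of the pairs $(S,\phi)$, where $S$ is a spectral curve and $\phi$ is a trivialisation of $L^{T+k}|_S$ with $|\phi\phi^\sigma|=1$.\label{spectral}\end{definition}

The spectral curve of a hyperbolic monopole has these properties, whatever the mass. Condition (ii) is \cite[Theorem 7]{MNS}, which states that $H^0(S,L^s(k-2,0))=0$ for $1\leq s\leq2m+1$. For the others see \cite{A,MS1}. Since $H^0(\sO_S)=\cx$, the function $\phi\phi^\sigma$ is constant, and $\sM_{k,m}$ is a circle bundle over the set of spectral curves.
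\par
Let $\sG=\sO_S(k-1,-1)$. Its Euler characteristic is zero, so $\sG_t$ is admissible for $t\in[0,T]$. We shall compute the matrices at the two ends. The computation does not use reality. It applies equally to a first-order deformation of $(S,\phi)$ over $R=\cx[\epsilon]/(\epsilon^2)$: the sheaves $\sG_t$ are then replaced by self-extensions, which are admissible, and all the constructions of \S\ref{sheaves} are $R$-linear. So let $R$ be this ring or $\cx$.
\par
Normalise the equation $P$ of $S$ so that the coefficient of $z^kw^k$ is $1$. Let $q_1(w)$ be the coefficient of $z^k$ in $P$, and $q_2(z)$ that of $w^k$. The frames $z^{k-1}$ and $w^{-1}$ of $\sG$ identify $V_1$ with $R[w]/(q_1)$ and $V_2$ with $R[z]/(q_2)$. Let $\rho_i(f)$ be the sum of the residues of $f/q_i$ at the zeros of $q_i$. If $\deg f<k$, it is the coefficient of degree $k-1$ in $f$. In $V_1$ we use the basis $1,w,\dots,w^{k-1}$, and in $V_2$ the coordinates $y\mapsto\rho_2(z^iy)$, $0\leq i<k$. Then $B$ is the companion matrix of $q_1$, and $C$ is the transposed companion matrix of $q_2$. From now on $a=(1,0,\dots,0)^\ast$.
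\par
At $t=0$, the section $\chi_0y$ is the polynomial of degree $<k$ in $z$ representing $y$, and
$$\psi_0x=\rho_1\Bigl(x(w')\,\frac{P(z,w')-P(z,w)}{w'-w}\Bigr),$$
where $\rho_1$ acts in the variable $w'$. Indeed, the coefficient of $z^k$ here is $x(w)$, while on $S$, near $D_2$, the expression equals $-w^{-1}\rho_1(xP)+O(w^{-2})$. Therefore
\begin{equation}p(0)=aa^\ast,\qquad u(0)_{ij}=\rho_2\rho_1(z^iw^jP).\label{left}\end{equation}
In other words, $u(0)$ is the matrix of coefficients of $P-q_1q_2$, which has degree $<k$ in each variable, with respect to the bases dual to the monomials.
\par
At $t=T$, view $\phi$ as a section of $L^T(k,-k)$. Write $\phi=\phi_1z^ke_1^T$ near $D_1$ and $\phi=\phi_2w^{-k}e_2^T$ near $D_2$, with invertible functions $\phi_1,\phi_2$ on $S$. Then $\psi_Tx=\phi f(w)$, where $f$ is the polynomial of degree $<k$ representing $x/\phi_1\in V_1$. Therefore
\begin{equation}u(T)=b\,b^\dagger,\qquad b=-\phi_2|_{D_2}\in V_2,\qquad b^\dagger(x)=\rho_1(x/\phi_1).\label{right}\end{equation}

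\begin{theorem} The map $(S,\phi)\mapsto(q_1,u(0),b)$ is a bijection from $\sM_{k,m}$ to the set of triples, consisting of a monic polynomial of degree $k$, a Hermitian matrix and a vector, with the following property. The Hermitian solution of \eqref{flow} with this $u(0)$, with $B$ the companion matrix of $q_1$ and with $p(0)=aa^\ast$, exists on $[0,T]$ and satisfies $u(T)=bb^\ast$. Moreover $\phi\phi^\sigma=(-1)^{k+1}$ on $\sM_{k,m}$.\label{nahm}\end{theorem}
\begin{proof} If $S$ is $\sigma$-invariant, then $C=B^\ast$ and the matrices \eqref{left} are Hermitian. So is the whole solution. By \eqref{symm}, $\phi\phi^\sigma=(-1)^k\phi_2\,\ol{\sigma^\ast\phi_1}$ near $D_2$. Hence $b=c(b^\dagger)^\ast$, where $c=(-1)^{k+1}\phi\phi^\sigma$. As $u(T)$ is Hermitian, $c=\pm1$, and Lemma \ref{pos} gives $c=1$. The triple determines $P$ by \eqref{left}, and then $b$ determines $\phi$.
\par
For surjectivity, note that every matrix $u(0)$ is given by \eqref{left} for a unique $P$ with prescribed $q_1,q_2$. The identity $P=(-1)^k\det M$ is polynomial in the coefficients of $P$, so it holds for all $P$. Consequently, if in an admissible quadruple $p$ is the product of a cyclic column for $B$ and a cyclic row for $C$, then its sheaf is $\sO_S(k-1,-1)$, where $S=\{\det M=0\}$.
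\par
Given a triple as in the statement, we apply this at $t=0$ and, after pulling back by $\iota$, at $t=T$. Lemma \ref{pos} supplies the cyclicity. We obtain $\sG_0\simeq\sO_S(k-1,-1)$ and $\sG_T\simeq\sO_S(-1,k-1)$, with $\sG_t=\sG_0\otimes L^t$ admissible in between by Proposition \ref{ODE}. Thus $S$ is a spectral curve. The matrix $u(T)$ fixes $b$ up to a phase, and this is matched by the phase of $\phi$.\end{proof}

\begin{corollary} A limit in $|\sO(k,k)|$ of spectral curves of mass $m$ is again such a curve, provided that it lies in $Q^\circ$.\label{closed}\end{corollary}
\begin{proof} The initial data \eqref{left} converge to admissible data. As long as the limiting solution exists and $0<t\leq T$, it has $p>0$ by Lemma \ref{pos}, and $u\geq0$ by continuous dependence. By Lemma \ref{extend} it exists on $[0,T]$. Finally $u(T)$ is a limit of matrices $bb^\ast$, so it has the same form.\end{proof}

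\section{Geometry of the moduli space: the vanishing theorem\label{vanishing}}

Let $Z$ be the total space of $L^{T+k}$ without the zero section. By Theorem \ref{nahm}, the graph $\hat S\subset Z$ of $\phi$ is invariant under the antiholomorphic involution $\tau(x)=(-1)^{k+1}/x^\sigma$. (The sign reflects our choice \eqref{symm} of a lift of $\sigma$.) The normal bundle of $\hat S$, regarded as a bundle on $S$, is an extension
\begin{equation}0\to\sO_S\to N\to\sO_S(k,k)\to0.\label{ext}\end{equation}
A section $v$ of $N$ is a first-order deformation $\delta_v$ of $(S,\phi)$. Locally it is the pair $(\delta_v\phi/\phi,\delta_vP)$ restricted to $S$, where $\phi$ has been extended holomorphically off the curve. Changing the extension adds a multiple of the second component to the first. Hence
$$v\wedge v'=(\delta_v\phi\,\delta_{v'}P-\delta_{v'}\phi\,\delta_vP)/\phi$$
is a well-defined section of $\sO_S(k,k)$. The involution $\tau$ induces a conjugation $v\mapsto\bar v$ on $H^0(N)$. By \eqref{symm} and \eqref{right},
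\begin{equation}\delta_{\bar v}C=(\delta_vB)^\ast,\qquad\delta_{\bar v}b=(\delta_vb^\dagger)^\ast.\label{conj}\end{equation}

Let $E=H^0(N(0,-1))$ be the space of sections vanishing on $D_2$, so that $\bar E=H^0(N(-1,0))$. For $v,v'\in E$, the product $\bar v\wedge v'$ is a section of $\sO_S(k-1,k-1)$. Since $\sO_Q(-1,-1)$ has no cohomology, it is the restriction of a unique polynomial of bidegree $(k-1,k-1)$. We define
$$h(v,v')=\text{the coefficient of $z^{k-1}w^{k-1}$ in $\bar v\wedge v'$}.$$

We shall compute $h$ by slicing $\hat S$. Let $\Rat_k$ be the space of rational functions $f/q$ with $q$ monic of degree $k$, $\deg f<k$, and $f,q$ coprime. It carries the symplectic form of Atiyah and Hitchin \cite{AH},
$$\Omega(\delta,\delta')=\sum_{q=0}\Res\frac{\delta f\,\delta'q-\delta'f\,\delta q}{fq}.$$

\begin{lemma} Suppose that $a^\ast(z-C)^{-1}b\in\Rat_k$, and that $[C,\Gamma]=xa^\ast-by$ for a matrix $\Gamma$, a column $x$ and a row $y$. Let $\nu$ be the variation $\nu C=-xa^\ast$, $\nu b=\Gamma b$. Then, for any variation $\delta$ of $(C,b)$,
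$$\Omega(\delta,\nu)=\tr(\Gamma\,\delta C)+y\,\delta b.$$\label{ham}\end{lemma}
\begin{proof} The map $(\Gamma,x,y)\mapsto[C,\Gamma]-xa^\ast+by$ is onto, since a matrix annihilating its image under the trace pairing commutes with $C$ and kills the cyclic vector $b$. Its kernels thus form a vector bundle over the space of pairs $(C,b)$, and by continuity we may assume that $C$ has distinct eigenvalues $c_i$. Choose a basis in which $C$ is diagonal and $a^\ast=(1,\dots,1)$. Adding $([U,C],Ub)$ to $(\delta C,\delta b)$, where $a^\ast U=0$, changes neither side of the formula. So we may assume that $\delta C$ is diagonal too.
\par
The hypothesis now reads $x_i=b_iy_i$ and $\Gamma_{ij}=b_i(y_i-y_j)/(c_i-c_j)$ for $i\neq j$. The numerator $f=a^\ast\operatorname{adj}(z-C)b$ does not change when a multiple of $xa^\ast$ is added to $C$. Hence $\nu c_i=-b_iy_i$ and
$$\frac{\nu f}f(c_i)=\Gamma_{ii}+\sum_{j\neq i}\frac{(y_i-y_j)b_j}{c_i-c_j},\qquad b_i\frac{\delta f}f(c_i)=\delta b_i-\sum_{j\neq i}\frac{b_i\,\delta c_j+b_j\,\delta c_i}{c_i-c_j}.$$
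Substituting these in $\Omega(\delta,\nu)=\sum_i\bigl(\delta c_i\,\frac{\nu f}f(c_i)-\nu c_i\,\frac{\delta f}f(c_i)\bigr)$ gives
$$\tr(\Gamma\,\delta C)+y\,\delta b-\sum_{i\neq j}\frac{y_jb_j\,\delta c_i+y_ib_i\,\delta c_j}{c_i-c_j}.$$
The last sum vanishes by antisymmetry.\end{proof}

\begin{proposition} Let $v\in E$, and put $\Lambda=\delta_vB$, $\ell=\delta_vb^\dagger$. The variation $\delta_v$ satisfies the hypotheses of Proposition \ref{squares}, and
\begin{equation}h(v,v)=|\tr\Lambda|^2+\tr(\Lambda^\ast\delta_v\Gamma_T)+\hat\ell\,\ell^\ast.\label{hformula}\end{equation}
The form $h$ is Hermitian and positive-definite on $E$.\label{key}\end{proposition}
\begin{proof} As $v$ vanishes on $D_2$, we have $\delta_vq_2=0$, $\delta_vC=0$ and $\delta_vb=0$. The boundary conditions of Proposition \ref{squares} follow from \eqref{left} and \eqref{right}.
\par
For $w$ near $\infty$, let $r_w\in\Rat_k$ have denominator $P(z,w)/q_1(w)$ and numerator congruent to $-\phi_2$. For any $v',v''\in H^0(N)$, the definitions give
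\begin{equation}\Omega(\delta_{v'}r_w,\delta_{v''}r_w)=\sum\Res_z\frac{v'\wedge v''}P.\label{slice}\end{equation}
If $v'\wedge v''$ is a polynomial of degree $<k$ in $z$, this sum is its coefficient of $z^{k-1}$ divided by $q_1(w)$. So, for $v,v'\in E$,
\begin{equation}\sum\Res_z\frac{\bar v\wedge v'}P=\frac{h(v,v')}w+O(w^{-2}).\label{hlimit}\end{equation}

We now expand $r_w$, working over $R$. In the frame $\chi_0$, which consists of polynomials of degree $<k$ in $z$, the residue functional is $a^\ast$ for every $w$. Hence $r_w=a^\ast(z-C_w)^{-1}b_w$, where $\chi_0b_w=-\phi_2$ and $C_w$ is the matrix of multiplication by $z$. By \eqref{rel}, $C_w=C-u(0)(w-B)^{-1}p(0)$. The product $q_1(w)\phi$ is a section of $\sG_T(0,1)$, and restriction to $D_2$ shows that it equals $-\chi_Tb$. Using \eqref{jet} and $w^{-k}q_1=1-\tr B/w+\dots$, we get
$$C_w=C-xa^\ast/w+O(w^{-2}),\qquad b_w=b+\Gamma b/w+O(w^{-2}),$$
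where $x=u(0)a$ and $\Gamma=\Gamma_T+(\tr B)1$.
\par
Since $uG+(z-C)K'=1=Hp+K'(z-C)$, equation \eqref{flow} gives $\frac d{dt}(up)=[C,\fp{K'}]$. Therefore $[C,\Gamma]=xa^\ast-by$ with $y=b^\dagger p(T)$. Applying $\delta_v$, we see that $(\delta_v\Gamma,\delta_vx,\delta_vy)$ satisfies the hypothesis of Lemma \ref{ham}, and that $w\,\delta_vr_w$ tends to the corresponding vector $\nu$. Note that $\delta_vy=\hat\ell$. By \eqref{slice}, \eqref{hlimit} and \eqref{conj},
$$h(v,v)=\Omega(\delta_{\bar v}r_\infty,\nu)=\tr(\delta_v\Gamma\,\Lambda^\ast)+\hat\ell\,\ell^\ast,$$
which is \eqref{hformula}.
\par
By \eqref{energy}, $h(v,v)\geq0$. In particular the sesquilinear form $h$ is Hermitian. If $h(v,v)=0$, then $I\equiv0$, and so $\delta_vq_1=0$. As $B$ is a companion matrix, $\Lambda=0$. Proposition \ref{squares} now gives $\delta_vu(0)=0$, and hence $\delta_vP=0$. By \eqref{ext}, $v$ lies in $H^0(\sO_S)=\cx$. It vanishes on $D_2$, so $v=0$.\end{proof}

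\begin{theorem} For every $k\geq1$, every real $m>0$ and every $(S,\phi)\in\sM_{k,m}$, the bundles $N(-2,0)$, $N(-1,-1)$ and $N(0,-2)$ have no cohomology. The space $\sM_{k,m}$ is a manifold of dimension $4k$, and it carries a natural integrable and strongly integrable pluricomplex structure.\label{main}\end{theorem}
\begin{proof} Let $v\in E$ be a section of $N(-1,-1)$ or of $N(0,-2)$. Then $\bar v\wedge v$, as a section of $\sO(k-1,k-1)$, vanishes on $S\cap D_2$. This scheme has length $k$, so the section vanishes on all of $D_2$. Hence $h(v,v)=0$ and $v=0$. The case of $N(-2,0)$ follows by conjugation. By \eqref{ext}, $N(i,j)$ has Euler characteristic $2k(i+j+2)$, so the three groups $H^1$ vanish as well.
\par
We now use \cite[Theorem 6.6]{BS}. It says that the curves in $Z$ which project isomorphically onto divisors of $\sO(k,k)$ and satisfy \eqref{vanish} form a smooth open subset of the Douady space, and that the $\tau$-invariant part of this subset has an integrable and strongly integrable pluricomplex structure. The complexified tangent space is $H^0(N)$, and the vectors of type $(1,0)$ for $J_\zeta$ are the sections vanishing on $\{z=\zeta\}$. Since condition (ii) of Definition \ref{spectral} is open, $\sM_{k,m}$ is open in this manifold.\end{proof}

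\begin{remark} The theorem fails for $m=0$ and $k\geq2$ \cite[\S10]{BS}. It also fails for every other integer twist. Only $N(m,-m-2)$ with $m\geq1$ and their conjugates need to be considered. Take the axially symmetric $2$-monopole of integer mass $m$ \cite{MNS}. In the coordinates $(\zeta,\eta)$, its curve consists of the lines $\eta=a_\pm\zeta$ with $a_\pm=e^{\pm i\pi/(2m+2)}$, which meet in nodes at $0$ and $\infty$. As computed in the proof of \cite[Theorem 8.3]{BS}, the class of \eqref{ext} is represented on these lines, up to a constant, by $\zeta^{-2}/\bigl(a_\pm(a_\pm-a_\mp)\bigr)$. This cocycle is the image of the section $1$ of $\sO_S(m+2,-m)$ in $H^1(\sO_S(m,-m-2))$. In the frame at infinity it has the values $a_\pm^{m+1}/(a_\pm-a_\mp)$, which are equal. So it is a coboundary, and $H^0(N(m,-m-2))\neq0$. This contradicts the Appendix to the April 2011 version of \cite{BS}, which we do not use.\label{sharp}\end{remark}

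\section{Geometry of the moduli space: the metric\label{themetric}}

By \eqref{vanish} and the Koszul sequences of the pairs $(D_1,D_2)$ and $(\{w=0\},D_2)$ on $S$,
$$H^0(N)=E\oplus\bar E=E\oplus wE,\qquad\dim E=2k.$$
Slicing $\hat S$ along $D_1$ gives a map
\begin{equation}r:\sM_{k,m}\to\Rat_k,\qquad r=b^\dagger(w-B)^{-1}a,\label{r}\end{equation}
with denominator $q_1$ and numerator congruent to $1/\phi_1$. The variation $\delta_vr$ is zero exactly when $v\in\bar E$. So $v\mapsto\delta_vr$ maps $E$ isomorphically onto the holomorphic tangent space of $\Rat_k$.
\par
For $v,v'\in E$, let $\omega(v,v')$ be the image of $v\wedge v'$ under the connecting homomorphism
$$H^0(\sO_S(k,k-2))\to H^1(Q,\sO(0,-2))\simeq\cx.$$
This is Nash's symplectic form \cite{Nash}. It can be computed on any fibre of $\pi_1$, and we normalise it as $-\sum\Res_w(v\wedge v')/P$. Computing on $D_1$ gives
\begin{equation}\omega(v,v')=\Omega(\delta_vr,\delta_{v'}r).\label{omega}\end{equation}
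Following \cite[\S5]{BS}, with the two factors of $Q$ interchanged, we define a complex symmetric bilinear form on $H^0(N)$ by
$$g(v_0+wv_1,\,v_0'+wv_1')=\omega(v_1,v_0')+\omega(v_1',v_0),\qquad v_i,v_i'\in E.$$
It is the product of $\omega$ and the symplectic form on $H^0(\sO(0,1))$. Hence it is invariant under $SL(2,\cx)$, and under the circle which rotates $\phi$. The other choice of factor gives the conjugate form, so by the next theorem the choice does not matter.

\begin{theorem} The form $g$ is real and positive-definite on $T\sM_{k,m}$. It is Hermitian for every complex structure $J_\zeta$, $\zeta\in\oP^1$.\label{metric}\end{theorem}
\begin{proof} The space $E$ is isotropic by definition. If $v_0+wv_1\in\bar E$, then $v_0=-wv_1$ on $S\cap D_1$. So $v_1\wedge v_0$ vanishes there, and $\omega(v_1,v_0)=0$. Thus $\bar E$ is isotropic too.
\par
For $v\in E$ write $\bar v=v^\flat+wv^\sharp$ with $v^\flat,v^\sharp\in E$. The map $v\mapsto v^\sharp$ is injective, since $E\cap\bar E=0$. By \eqref{conj}, the rational function $\delta_{\bar v}r_\infty$ is obtained from $\delta_vr$ by conjugating its coefficients. So \eqref{omega}, \eqref{slice} and \eqref{hlimit} give, for $v',v\in E$,
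\begin{equation}\ol{\omega(v',v)}=\lim_{w\to\infty}\sum\Res_z\frac{\bar v'\wedge(v^\flat+wv^\sharp)}P=h(v',v^\sharp).\label{omegah}\end{equation}
Every real tangent vector is $v+\bar v$ for some $v\in E$, and
\begin{equation}g(v+\bar v,v+\bar v)=2g(v,\bar v)=2\omega(v^\sharp,v)=2h(v^\sharp,v^\sharp).\label{gh}\end{equation}
By Proposition \ref{key}, this is positive when $v\neq0$.
\par
The vectors of type $(0,1)$ for $J_\zeta$ are the sections vanishing on $\{w=\bar\zeta\}$. They form the space $(w-\bar\zeta)E$, or $E$ if $\zeta=\infty$. This space is isotropic, so $g$ is Hermitian for $J_\zeta$.\end{proof}

To prove completeness, we show that a path of finite length keeps the spectral curve away from $\ol\Delta$.

\begin{lemma} There is a constant $c_k$, depending only on $k$, such that every real tangent vector $x$ to $\sM_{k,m}$ satisfies
$$\sup_{z\in\cx}\left|\frac{\delta_xP(z,\bar z)}{P(z,\bar z)}\right|\leq c_k\,g(x,x)^{1/2}.$$\label{lip}\end{lemma}
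\begin{proof} Let $\mu=\tr(pu)=b^\ast p(T)b$, and let $\xi\in E$ be the vector with $\delta_\xi r=r$. For $\xi$ we have $\Lambda=0$ and $\ell=b^\ast$. By \eqref{hformula} and \eqref{energy}, $h(\xi,\xi)=\hat\ell b\geq\hat\ell\,p(T)^{-1}\hat\ell^\ast$. The Cauchy--Schwarz inequality gives $|\hat\ell b|^2\leq\mu\,\hat\ell\,p(T)^{-1}\hat\ell^\ast$, and hence $h(\xi,\xi)\leq\mu$.
\par
Write $x=v+\bar v$ with $v\in E$. By \eqref{omega}, $\tr\delta_xB=\omega(v,\xi)$. Using \eqref{omegah} and \eqref{gh}, we obtain
\begin{equation}|\tr\delta_xB|^2=|h(\xi,v^\sharp)|^2\leq\tfrac12\mu\,g(x,x).\label{trace}\end{equation}
In the coordinate $s=1/z$ on $\ol\Delta$, formula \eqref{det} reads
$$\log\bigl(|s|^{2k}P\bigr)=\log|\det(1-sB^\ast)|^2+\mu|s|^2+O(|s|^3).$$
So \eqref{trace} is the inequality
\begin{equation}\bigl|\partial_{\bar z}(\delta_xP/P)\bigr|^2|dz|^2\leq\tfrac12\,g(x,x)\,\bigl(\partial_z\partial_{\bar z}\log P\bigr)|dz|^2\label{grad}\end{equation}
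at the point $\infty$ of $\ol\Delta$. Both sides are independent of the normalisation of $P$ and are $SL(2,\cx)$-equivariant. Hence \eqref{grad} holds on all of $\ol\Delta$.
\par
Since $u(0)>0$, \eqref{left} shows that $P(z,\bar z)=\sum_{i=0}^k|f_i(z)|^2$ for polynomials $f_i$ of degree at most $k$ (this is the holomorphic sphere of \cite{MNS}). The matrix $\Pi=(f_i\bar f_j/P)$ satisfies $\|d\Pi\|^2=2(\partial_z\partial_{\bar z}\log P)|dz|^2$. On a real line in $\cx$, the real and imaginary parts of its entries are rational functions of degree at most $2k$ with values in $[-1,1]$. Each has total variation at most $4k$. Now $\delta_xP/P$ is real and vanishes at $\infty$, so integrating \eqref{grad} along a line proves the lemma.\end{proof}

\begin{theorem} The metric $g$ on $\sM_{k,m}$ is complete.\label{complete}\end{theorem}
\begin{proof} On a closed metric ball centred at a monopole with polynomial $P_0$, Lemma \ref{lip} gives $c^{-1}P_0\leq P\leq cP_0$ on $\ol\Delta$, for some constant $c$. These inequalities define a compact set of curves, all contained in $Q^\circ$. By Corollary \ref{closed}, the spectral curves among them form a compact set. The ball is a closed subset of a circle bundle over this set, so it is compact.\end{proof}

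\begin{remark} Franchetti and Harland conjectured in \cite{FH1} that their splitting of the tangent bundle, their skew pairings and their almost complex structures agree with those of \cite{Nash,BS}. Their $L^2$-form would then be a constant multiple of $g$. They have since computed this form for $k=2$, $m=1/2$ \cite{FH2}. They find that it is real and positive on the inversion-symmetric monopoles, but not real on the whole moduli space. Given this computation, Theorem \ref{metric} shows that no identification of the real tangent bundles makes the $L^2$-form a constant multiple of $g$.\label{L2}\end{remark}

\section{Geometry of the moduli space: rational maps\label{rational}}

It remains to identify $\sM_{k,m}$ as a manifold. Call a Hermitian solution on $[0,T]$ {\em positive} if $p>0$ and $u>0$ throughout, except that $p(0)$ and $u(T)$ are allowed to have rank one. We write $f\asymp f'$ if each of two nonnegative matrix functions is bounded by a constant multiple of the other. By Lemma \ref{pos} and its reflection, a positive solution satisfies
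\begin{equation}p(t)\asymp p(0)+t,\qquad u(t)\asymp u(T)+(T-t).\label{asymp}\end{equation}

\begin{lemma} Let $(p,u)$ and $(p',u')$ be positive solutions on $[0,T]$ with the same $B$. If $p(0)\leq p'(0)$ and $u'(T)\leq u(T)$, then $p\leq p'$ and $u'\leq u$ on $[0,T]$.\label{compare}\end{lemma}
\begin{proof} By \eqref{asymp}, there is a least $c\geq1$ such that $X=cp'-p\geq0$ and $U=u-u'/c\geq0$ on $[0,T]$. Suppose that $c>1$.
\par
Let $(p_s,u_s)=(p+sX,u-sU)$, $0\leq s\leq1$, be the segment joining the solutions $(p,u)$ and $(cp',u'/c)$. These pairs are admissible. Indeed, if $s<1$ and $M_s$ annihilates $(x,y)$, then $x^\ast u_sx+y^\ast p_sy=0$. It follows that $ux$, $py$, $\beta x$ and $\beta^\ast y$ all vanish, so $M$ annihilates $(x,y)$. Differentiating $M_s^{-1}$ in $s$ now gives
$$\dot X=\int_0^1\fp{K_sXK_s^\ast+G_sUG_s}ds\geq\int_0^1\fp{K_sXK_s^\ast}ds.$$

We have $X(0)\geq(c-1)p'(0)$. If $X(0)$ is singular, it therefore dominates $\alpha\alpha^\ast$ for some cyclic vector $\alpha$ of $B$. For $x\neq0$, the function $x^\ast K_s\alpha$ is not identically zero: it is the restriction to $\ol\Delta$ of a rational function of $(z,w)$ which equals $x^\ast(w-B)^{-1}\alpha$ on $D_1$. Hence $\dot X(0)$ is positive-definite on the kernel of $X(0)$, and $X>0$ for small $t>0$. As long as $X>0$,
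$$\frac d{dt}\log\det X\geq k\int_0^1\bigl\langle|\det K_s|^{2/k}\bigr\rangle ds,$$
which is bounded below. So $X>0$ on $(0,T]$, and $X\asymp X(0)+t$. By \eqref{asymp}, $X\geq\varepsilon p'$ for some $\varepsilon>0$. The reflected argument gives $U\geq\varepsilon u$, after decreasing $\varepsilon$. This contradicts the minimality of $c$.\end{proof}

We shall use Atiyah's theorem \cite{A} in the form recalled in \cite[\S9.1]{BS}. For $2m\in\oN$, slicing the lifted spectral curve along a fibre, as in \eqref{r}, is a bijection from the gauge-theoretic moduli space of framed monopoles onto $\Rat_k$.

\begin{theorem} For every real $m>0$, the map $r:(\sM_{k,m},-J_\infty)\to\Rat_k$ is biholomorphic. If $2m\in\oN$, every point of $\sM_{k,m}$ comes from a monopole.\label{rat}\end{theorem}
\begin{proof} We saw after \eqref{r} that $r$ is a local biholomorphism. A point of $\Rat_k$ is the same as a companion matrix $B$ together with a cyclic vector $b$ for $B^\ast$. By Theorem \ref{nahm}, we must show that the problem $p(0)=aa^\ast$, $u(T)=bb^\ast$ has exactly one Hermitian solution on $[0,T]$. Uniqueness follows from Lemmas \ref{pos} and \ref{compare}. Together with Atiyah's theorem, this proves both statements for $T\in\oN$.
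\par
Let $\sU\subset\Rat_k\times(0,\infty)$ be the set of $(B,b,T)$ for which a solution exists. It is a nonempty subset of a connected space, so it suffices to show that it is open and closed.
\par
Consider the map $u(0)\mapsto u(T)$ on Hermitian matrices. A vector in the kernel of its differential gives a variation as in Proposition \ref{squares} with $\Lambda=0$ and $\ell=0$. Then \eqref{energy} forces $I\equiv0$, and the variation is zero. By the implicit function theorem, $\sU$ is open.
\par
Let $(B_n,b_n,T_n)\in\sU$ converge to $(B,b,T)$, with solutions $(p_n,u_n)$. Choose an integer $T'>T$, and take the solution for $(B,b,T')$. If we replace $B$ by $B_n$ and keep its initial data, we obtain for large $n$ positive solutions $(p_n',u_n')$ on $[0,T_n]$. They are uniformly bounded, $p_n'(0)=aa^\ast$, and $u_n'$ is uniformly positive. Similarly, we may replace $(B,b)$ by $(B_n,b_n)$ in its final data, solve backwards and shift the time. This gives uniformly bounded positive solutions $(p_n'',u_n'')$ on $[0,T_n]$, with $u_n''(T_n)=b_nb_n^\ast$ and with $p_n''$ and $u_n''(0)$ uniformly positive.
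\par
For a large constant $c$, we can apply Lemma \ref{compare} to compare $(p_n,u_n)$ with $(p_n'/c,cu_n')$ and with $(cp_n'',u_n''/c)$. This yields
$$u_n''/c\leq u_n\leq cu_n',\qquad 0\leq p_n\leq cp_n''.$$
A subsequence of $u_n(0)$ thus converges to a positive-definite matrix. By \eqref{left}, the corresponding $P$ is positive on $\ol\Delta$, so the limiting initial data are admissible. The solution with these data is a limit of the $(p_n,u_n)$, and hence it is bounded on its interval of existence in $[0,T)$. As $P$ is constant along it, it exists on $[0,T]$, and $u(T)=bb^\ast$. Therefore $\sU$ is closed.\end{proof}

By $SL(2,\cx)$-invariance, the same holds for the slice along any fibre $\{z=\zeta\}$ and the complex structure $-J_\zeta$.

\end{document}
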